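\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{center}
{\Large Isochronous potentials in the plane: classification, and periodic orbits without polynomial integrals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We find all real analytic potentials in the plane whose trajectories near an equilibrium are periodic with a common least period. No symmetry, separability or integrability is assumed. There are three families, each depending on arbitrary functions. The first separates in Cartesian coordinates. The other two are new, apart from separable members such as the Tremblay--Turbiner--Winternitz potential with $k=1$. They include potentials, analytic in the whole plane, for which every trajectory is closed and the only integrals of motion polynomial in the momenta are the polynomials in the Hamiltonian.
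\end{abstract}

\section{Introduction}

Tremblay, Turbiner and Winternitz \cite{TTW} studied the classical motion in the potential
\begin{equation}\label{TTW}
V=\omega^2r^2+\frac{\alpha k^2}{r^2\cos^2k\varphi}+\frac{\beta k^2}{r^2\sin^2k\varphi}
\end{equation}
and found that every bounded trajectory closes when $k$ is rational. They took this as evidence that the system is superintegrable, with three independent integrals polynomial in the momenta. This was soon confirmed, in classical and in quantum mechanics \cite{KMP,KKM}.

Two general questions lie behind that work. Which potentials have closed trajectories? Must such a potential have polynomial integrals? Answers are known when a symmetry or a separation of variables is imposed. Bertrand \cite{Ber} treated central potentials. Onofri and Pauri \cite{OP} treated potentials that separate in Cartesian or polar coordinates (see also \cite{GK,EWY}). In these cases a quadratic integral is present from the start. To our knowledge, all real planar potentials previously known to have closed bounded trajectories are separable.

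On a line, the potentials whose period does not depend on the energy are classical: they are the shears of a parabola \cite{LL,Ur,BM}. Chalykh and Veselov \cite{CV} determined the rational ones and remarked that little is known in several dimensions.

This article answers both questions for isochronous motion in the plane. We call a real analytic potential $V$, defined near a critical point, an \emph{isochronous well} if all nonconstant solutions of
\begin{equation}\label{H}
H=\tfrac12|p|^2+V(x)
\end{equation}
that start near the equilibrium have the same least period. We prove the following.
\begin{enumerate}
\item Every isochronous well in the plane belongs to one of three explicit families, which we call Cartesian, ruled and twisted. All members of these families are isochronous (Theorem \ref{class}).
\item The twisted family contains potentials that are analytic on all of $\R^2$, have only periodic trajectories, and admit no polynomial integral independent of $H$ (Theorems \ref{global} and \ref{nonint}). In particular they are not separable.
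\end{enumerate}
A common least period forces the two frequencies of small oscillations to be equal, which for (\ref{TTW}) means $k=1$. We do not classify wells with unequal frequencies, or wells whose period depends on the energy.

In Section 2 we construct the three families. In Section 3 we prove that there are no others. Section 4 locates the potential (\ref{TTW}) in the list. The examples on the whole plane are given in Section 5.

\section{Construction of isochronous potentials}

\subsection{The basic equations}

We place the equilibrium at the origin, put $V(0)=0$, and scale $V$ so that the period is $2\pi$. The mean over $0\le t\le2\pi$ is denoted by $\langle\cdot\rangle$. Near the equilibrium the flow $\Phi_t$ is an action of the circle. If $L_t$ is the linearized flow, the map
\begin{equation}\label{Boch}
z\mapsto\langle L_{-t}\Phi_t(z)\rangle
\end{equation}
is tangent to the identity and conjugates $\Phi_t$ to $L_t$. So all nonzero solutions of the linearized equations have least period $2\pi$, and
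\begin{equation}\label{VW}
V=\tfrac12|x|^2+W(x),\qquad W=O(|x|^3).
\end{equation}
Conversely, if (\ref{VW}) holds and all small solutions are $2\pi$-periodic, the same conjugacy shows that $2\pi$ is their least period.

The isochronous wells on a line are the functions $v_a$ defined by
\begin{equation}\label{va}
v_a\big(U+a(U)\big)=\tfrac12U^2,
\end{equation}
where $a$ is even and analytic with $a(0)=0$ \cite{LL,Ur,BM}. They give the first family, the \emph{Cartesian} wells
\begin{equation}\label{cart}
V=v_{a_1}(x_1)+v_{a_2}(x_2).
\end{equation}

\subsection{Moving a potential along level curves}

Formula (\ref{va}) translates the two points $\pm U$ by the same amount. We generalize it by applying the same rigid motion to two level curves.

Let $V_0(q)$ be an isochronous well, with Hamiltonian $H_0=\frac12|P|^2+V_0(q)$. Let $\delta(q)$ be analytic, with $\delta(0)=0$ and $\nabla\delta(0)\ne0$. Let $g_\sigma$ be an analytic family of Euclidean motions, with linear parts $R_\sigma$, such that $g_{-\sigma}=g_\sigma$ and $g_0=\mathrm{id}$. The map $q\mapsto g_{\delta(q)}q$ is tangent to the identity, so we can define
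\begin{equation}\label{move}
V\big(g_{\delta(q)}q\big)=V_0(q),\qquad
Q(q,P)=P\cdot R_\sigma^{-1}\pa_\sigma(g_\sigma q)\big|_{\sigma=\delta(q)}.
\end{equation}

\begin{lemma}\label{twist}
Suppose that there is a positive analytic function $\Lambda(q)$ with the following property. Along every small trajectory of $H_0$, parametrized by $\tau=\int dt/\Lambda$, both $\delta$ and $Q$ are odd about every zero of $\delta$. Then $V$ is an isochronous well.
\end{lemma}

\begin{proof}
Put $x=g_{\delta(q)}q$ and $p=R_{\delta(q)}P$. Then $H=H_0(q,P)$ and $p\cdot dx=P\cdot dq+Q\,d\delta$. Next put $(q,P)=\Phi^0_t(z)$, where $\Phi_t^0$ is the flow of $H_0$. In the variables $(z,t)$, the trajectories of $H$ are the integral curves of the kernel of
\begin{equation}\label{Omega}
\Omega=d(p\cdot dx-H\,dt)=\Omega_0+dQ\wedge d\delta ,
\end{equation}
where $\Omega_0$ is the standard symplectic form in $z$. The two systems have the same linearization, so $\dot z=O(|z|^2)$ along these curves.

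Let $\mathcal U$ be the open set of small $z\ne0$ whose direction is close to that of $(0,\nabla\delta(0))$. For $z\in\mathcal U$ the $2\pi$-periodic function $t\mapsto\delta$ is, after division by $|z|\,|\nabla\delta(0)|$, close to $\sin t$ in the $C^1$ norm. Its zeros $t_j(z)\approx j\pi$ are therefore simple, and $t_{j+2}=t_j+2\pi$. Let $\tau_j(z)$ be the corresponding values of $\tau$. Define analytic involutions of $\mathcal U\times\R$ by
\[
\iota_j:\ (z,\tau)\mapsto\big(z,\,2\tau_j(z)-\tau\big).
\]
They fix $z$ and change the signs of both $\delta$ and $Q$. Hence they preserve $\Omega$ and permute its maximal integral curves. Since $\iota_1$ exchanges the zeros $\tau_0$ and $\tau_2$, the product $\iota_1\iota_0$ is the shift of $\tau$ by $\tau_2-\tau_0$. This is the map $(z,t)\mapsto(z,t+2\pi)$.

Take an initial value $z$ that is small enough and whose direction is close enough to that of $(0,\nabla\delta(0))$. Since $\dot z=O(|z|^2)$, its trajectory stays in $\mathcal U$ for $-1\le t\le\pi+1$. It thus meets the hypersurfaces $t=t_0(z)$ and $t=t_1(z)$, so it contains a fixed point of $\iota_0$ and a fixed point of $\iota_1$. It is then invariant under both involutions, and so it is $2\pi$-periodic. The time $2\pi$ map of $H$ is therefore the identity on an open set adjacent to the origin. By analyticity it is the identity near the origin.
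\end{proof}

\subsection{The ruled potentials}

Let $a(U)$ be an even analytic curve in $\R^2$ with $a(0)=0$. Let $n(U)$ be an even analytic unit vector such that $a'=\lambda n$; the function $\lambda$ is then odd. The \emph{ruled} well is defined by
\begin{equation}\label{ruled}
V\big(q+a(U)\big)=\tfrac12|q|^2,\qquad\text{where $U=U(q)$ solves}\quad n(U)\cdot q=U .
\end{equation}
On each straight line $U=\mathrm{const}$ it coincides with an isotropic oscillator centered at $a(U)$.

We apply Lemma \ref{twist} with $V_0=\frac12|q|^2$, $\delta=U$ and $\Lambda=1-n'(U)\cdot q$. The matrix $S=qq^T+PP^T$ is conserved by $H_0$, and
\begin{align*}
\frac{dU}{d\tau}&=n\cdot P,\\
\frac{d^2U}{d\tau^2}&=(n'\cdot P)(n\cdot P)-(1-n'\cdot q)\,n\cdot q=-U+n'(U)\cdot S\,n(U).
\end{align*}
The last expression is odd in $U$. By uniqueness of solutions, $U(\tau)$ is odd about each of its zeros. So is $Q=\lambda(U)\,dU/d\tau$. Hence (\ref{ruled}) is isochronous. The argument holds in any dimension.

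\subsection{The twisted potentials}

Fix real constants $\kappa$ and $m_1,m_2\neq0$, and put
\[
s(\phi)=\frac{\sinh\sqrt\kappa\,\phi}{\sqrt\kappa},\qquad c(\phi)=\cosh\sqrt\kappa\,\phi,\qquad h=c+s .
\]
These functions are real for all $\kappa$, with $s=\phi$ and $c=1$ for $\kappa=0$. Introduce coordinates $\phi_i$ by $m_iq_i=\int_0^{\phi_i}h$, and write $s_i=s(\phi_i)$, and likewise $c_i$ and $h_i$. Let
\begin{equation}\label{V0}
V_0=\frac{s_1^2}{2m_1^2}+\frac{s_2^2}{2m_2^2},\qquad \delta=\phi_1-\phi_2 .
\end{equation}
This is the Cartesian well with
\begin{equation}\label{akappa}
a_i(U)=\frac{\sqrt{1+\kappa m_i^2U^2}-1}{\kappa m_i}=\frac{m_i}2U^2-\frac{\kappa m_i^3}{8}U^4+\dots
\end{equation}
Such one-dimensional wells are known \cite{SS,Do}. What matters here is that both summands have the same $\kappa$.

The vector field
\[
\xi=\big(m_1(1+\kappa m_2q_2),\ -m_2(1+\kappa m_1q_1)\big)
\]
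generates rotations about a point, or translations if $\kappa=0$. Denote its flow by $e^{\sigma\xi}$. For any even analytic function $\theta$ with $\theta(0)=0$, the \emph{twisted} well is defined by
\begin{equation}\label{twisted}
V\big(e^{\theta(\delta(q))\,\xi}\,q\big)=V_0(q).
\end{equation}

We check the hypothesis of Lemma \ref{twist}. With $w_i=m_iP_i$, the equations of $H_0$ are
\[
\dot\phi_i=\frac{w_i}{h_i},\qquad \dot w_i=-\frac{s_ic_i}{h_i}.
\]
Since $1+\kappa m_iq_i=c_i+\kappa s_i$, we have $Q=\theta'(\delta)K$, where
\[
K=P\cdot\xi=(c_2+\kappa s_2)w_1-(c_1+\kappa s_1)w_2 .
\]
Put also $M_1=s_2w_1-s_1w_2$ and $M_2=s_1s_2+w_1w_2$. The addition formulas for $s$ and $c$ give
\[
c_2h_1-c_1h_2=s(\delta),\qquad
(c_2+\kappa s_2)h_2s_1c_1-(c_1+\kappa s_1)h_1s_2c_2=s(\delta)c(\delta).
\]
Taking $\Lambda=h_1h_2$, we obtain the closed system
\begin{equation}\label{closed}
\begin{aligned}
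\frac{d\delta}{d\tau}&=K+(1-\kappa)M_1, &\qquad \frac{dK}{d\tau}&=-s(\delta)c(\delta),\\
\frac{dM_1}{d\tau}&=s(\delta)M_2, & \frac{dM_2}{d\tau}&=-s(\delta)M_1 .
\end{aligned}
\end{equation}
It is invariant under $(\tau,\delta)\mapsto(-\tau,-\delta)$, with $K$, $M_1$, $M_2$ unchanged. So about any zero of $\delta$, the function $\delta$ is odd and $K$ is even. Hence $Q$ is odd, and (\ref{twisted}) is isochronous.

\section{The classification}

\begin{theorem}\label{class}
An analytic potential of the form (\ref{VW}) in the plane is an isochronous well if and only if, in suitable orthonormal coordinates, it is Cartesian (\ref{cart}), ruled (\ref{ruled}) or twisted (\ref{twisted}).
\end{theorem}

Sufficiency was proved in Section 2. We prove necessity first for formal power series, and establish convergence at the end. The homogeneous part of degree $e$ of a series $F$ is written $F_e$. The order of $F$ is the least $e$ with $F_e\ne0$, and $O(e)$ denotes terms of degree at least $e$.

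\subsection{The reduced action}

We use the variational reduction to the first harmonics, which is standard in the study of periodic orbits near an equilibrium \cite{We}. Let
\[
u(t)=X\cos t+Y\sin t,\qquad X,Y\in\R^2 .
\]
Let $G$ be the operator that multiplies $e^{ijt}$ by $1/(j^2-1)$ for $j\ne\pm1$ and annihilates $e^{\pm it}$. For a formal series $W$ of order $d\ge3$, the equation
\begin{equation}\label{zeta}
\zeta=G\,\nabla W(u+\zeta)
\end{equation}
has a unique solution $\zeta$ that is a formal series in $(X,Y)$ without constant term. Its coefficients are trigonometric polynomials, and $\zeta=G\nabla W_d(u)+O(d)$. Define
\[
\cA[W]=\big\langle W(u+\zeta)+\tfrac12|\zeta|^2-\tfrac12|\dot\zeta|^2\big\rangle,\qquad
\cB(F,\tilde F)=\big\langle\nabla F(u)\cdot G\nabla\tilde F(u)\big\rangle .
\]
By (\ref{zeta}), the expression for $\cA$ is stationary under variations of $\zeta$ without first harmonics. Consequently
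\begin{equation}\label{var}
\pa_\epsilon\cA[W+\epsilon F]\big|_{\epsilon=0}=\langle F(u+\zeta)\rangle ,
\end{equation}
and $\nabla_X\cA$, $\nabla_Y\cA$ are the means of $\nabla W(u+\zeta)$ multiplied by $\cos t$, $\sin t$.

\begin{lemma}\label{zero}
If $V$ is an isochronous well, then $\cA[W]=0$.
\end{lemma}

\begin{proof}
Write a small solution as $x=u+\zeta$, where $u$ consists of its first harmonics. Since $(X,Y)=(x(0),\dot x(0))+O(2)$, these solutions are parametrized analytically by $(X,Y)$. The equation $\ddot x+x+\nabla W(x)=0$ says that (\ref{zeta}) holds and that $\nabla W(x)$ has no first harmonics. So the gradient of $\cA$ vanishes, and $\cA$ has no constant term.
\end{proof}

\begin{lemma}\label{exp}
Let $W$, $\rho$, $D$, $E$ have orders $d\geq3$, $f>d$, $d_1>d$, $d_2>d$. Then
\begin{gather}
\cA[W]=\langle W(u)\rangle+\tfrac12\cB(W_d,W_d)+O(2d-1),\label{e1}\\
\cA[W+\rho]=\cA[W]+\langle\rho(u)\rangle+\cB(W_d,\rho_f)+O(f+d-1),\label{e2}\\
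\begin{split}
\cA[W+D+E]={}&\cA[W+D]+\cA[W+E]-\cA[W]\\
&+\cB(D_{d_1},E_{d_2})+O(d_1+d_2-1).
\end{split}\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
For (\ref{e1}), integrate (\ref{var}) along the path $\epsilon W$, $0\le\epsilon\le1$, on which $\zeta=\epsilon G\nabla W_d(u)+O(d)$. For (\ref{e2}), integrate along $W+\epsilon\rho$, on which $\zeta=G\nabla W_d(u)+O(d)$. For (\ref{e3}), note that
\[
\pa_{\epsilon'}\pa_\epsilon\cA[W+\epsilon D+\epsilon'E]=\langle\nabla D(u+\zeta)\cdot\pa_{\epsilon'}\zeta\rangle .
\]
By (\ref{zeta}) we have $\pa_{\epsilon'}\zeta=G\nabla E_{d_2}(u)+O(d_2)$. Now integrate over the unit square.
\end{proof}

\subsection{Elimination of the even terms}

For a form $F$ of odd degree, $\langle F(u)\rangle=0$. For a form of even degree, $\langle F(u)\rangle$ reduces at $Y=0$ to a positive multiple of $F(X)$, so it vanishes only if $F=0$. To eliminate these means we use John's operator \cite{Jo}
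\[
J=\pa_{X_1}\pa_{Y_2}-\pa_{X_2}\pa_{Y_1},\qquad J\langle F(u)\rangle=0 .
\]
Its effect on $\cB$ is expressed by the transvectants of binary forms,
\[
(F,\tilde F)_r=(\pa_1\pa_2'-\pa_2\pa_1')^rF(x)\tilde F(x')\big|_{x'=x},\qquad
[F,\tilde F]_r=\sum_{i=1}^2(\pa_iF,\pa_i\tilde F)_r .
\]

\begin{lemma}\label{john}
Let $F$, $\tilde F$ be forms of odd degrees $e$, $\tilde e$, and let $r\ge2$ be even. Then $J^r\cB(F,\tilde F)|_{Y=0}$ is a nonzero constant multiple of $[F,\tilde F]_r(X)$.
\end{lemma}

\begin{proof}
The function $\nabla\tilde F(u(t))$ has only even harmonics, and
\[
|\sin t|=-\frac2\pi\sum_{j\text{ even}}\frac{e^{ijt}}{j^2-1}.
\]
Therefore
\[
\cB(F,\tilde F)=-\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}|\sin(t-t')|\ \nabla F(u(t))\cdot\nabla\tilde F(u(t'))\,dt\,dt' .
\]
On a function of $x=u(t)$ and $x'=u(t')$, the operator $J$ acts as $\sin(t'-t)\,(\pa_1\pa_2'-\pa_2\pa_1')$. If $r\ge\min(e,\tilde e)$, both quantities in the lemma vanish. Otherwise the constant is
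\[
-\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}|\sin(t-t')|^{r+1}\cos^{e-1-r}t\ \cos^{\tilde e-1-r}t'\,dt\,dt' .
\]
It is negative, because both powers of the cosine are even.
\end{proof}

Carrying out one of the $r$ differentiations gives
\begin{equation}\label{hess}
[F,\tilde F]_r=\big((\pa_1^2-\pa_2^2)F,\ \pa_1\pa_2\tilde F\big)_{r-1}-\big(\pa_1\pa_2F,\ (\pa_1^2-\pa_2^2)\tilde F\big)_{r-1}.
\end{equation}
We also use a consequence of Euler's identity. If two nonzero forms of positive degrees $\nu$, $\tilde\nu$ have Jacobian $(F,\tilde F)_1=0$, then $\tilde F^{\nu}/F^{\tilde\nu}$ is constant.

\subsection{The lowest term and the linearized condition}

From now on $V$ is an isochronous well. We may assume $W\ne0$; let $d$ be its order. By (\ref{e1}) we have $\langle W_d(u)\rangle=0$, so $d$ is odd. In degree $2d-2$, Lemma \ref{john} gives $[W_d,W_d]_2=0$. By (\ref{hess}), the forms $(\pa_1^2-\pa_2^2)W_d$ and $2\pa_1\pa_2W_d$ then have zero Jacobian, so they are linearly dependent. When the axes are rotated, this pair rotates through twice the angle. We can thus arrange that $\pa_1\pa_2W_d=0$, that is,
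\[
W_d=\gamma_1x_1^d+\gamma_2x_2^d,\qquad\gamma_1\ne0 .
\]
We distinguish three cases. In each we define, for odd $e>d$, a space $\cK_e$ of forms of degree $e$:
\begin{center}
\begin{tabular}{lll}
Case I: & $\gamma_2=0$, & $\cK_e=\mathrm{span}(x_1^e,\ x_2^e,\ x_1^{e-1}x_2)$;\\[2pt]
Case II: & $\gamma_2\ne0$, $d=3$, & $\cK_e=\mathrm{span}(x_1^e,\ x_2^e,\ \eta^e)$;\\[2pt]
Case III: & $\gamma_2\ne0$, $d\ge5$, & $\cK_e=\mathrm{span}(x_1^e,\ x_2^e)$.
\end{tabular}
\end{center}
In Case II we have put $m_i=-2\gamma_i$ and $\eta=m_1x_1-m_2x_2$.

\begin{lemma}\label{kernel}
If $F$ is a form of odd degree $e>d$ and $[W_d,F]_r=0$ for all even $r\ge2$, then $F\in\cK_e$.
\end{lemma}

\begin{proof}
Put $\nu=d-2$, $A=\gamma_1x_1^\nu-\gamma_2x_2^\nu$ and $B=\pa_1\pa_2F$. If $B=0$ the claim is clear, so let $B\ne0$. By (\ref{hess}), $(A,B)_j=0$ for all odd $j$. Taking $j=1$ shows that $B^\nu/A^{e-2}$ is constant. In Case I this makes $B$ a multiple of $x_1^{e-2}$, and in Case II a multiple of $\eta^{e-2}$. The claim follows in both cases.

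In Case III the form $A$ has no repeated factor, so $B$ is a multiple of $A^l$ for an integer $l\ge2$. Rescaling $x_1$ and $x_2$ changes transvectants only by nonzero factors, so we may take $A=x_1^\nu+x_2^\nu$. Then
\[
(A,A^l)_\nu=\nu!\,(\pa_2^\nu-\pa_1^\nu)A^l .
\]
At the point $(1,0)$ this equals $(\nu!)^2\big(l-\binom{l\nu}{\nu}\big)$, which is not zero since $\nu\ge3$. This is a contradiction.
\end{proof}

\subsection{Comparison with the three families}

The formulas of Section 2 also make sense for formal series. We now choose formal even series in them so as to approximate $W$. Put $\bar v_a(x)=v_a(x)-x^2/2$, and call $V-\frac12|x|^2$ the anharmonic part of $V$. We define series $W^0$, $D$, $E$ as follows.

\medskip\noindent
\emph{Case I.} The data are even series $a_1=-\gamma_1U^{d-1}+\dots$ and $a_2,b=O(U^{d+1})$. Let $W^0=\bar v_{a_1}(x_1)$ and $D=\bar v_{a_2}(x_2)$. Let $W^0+E$ be the anharmonic part of the ruled well with $a=(a_1,b)$ and with $n$ along $(1,b'/a_1')$. Then $E=0$ when $b=0$.

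\medskip\noindent
\emph{Case II.} The data are even series $a_i=\frac12m_iU^2+\dots$ and $\theta=O(\delta^4)$. Define $\kappa$ by requiring the coefficient of $U^4$ in $a_2$ to be $-\kappa m_2^3/8$, as in (\ref{akappa}). Let $W^0$, $W^0+D$ and $W^0+E$ be the anharmonic parts of (\ref{V0}), (\ref{cart}) and (\ref{twisted}) respectively.

\medskip\noindent
\emph{Case III.} The data are even series $a_i=-\gamma_iU^{d-1}+\dots$. Let $W^0$ be the anharmonic part of (\ref{cart}), and $D=E=0$.

\medskip
We need to know where each coefficient of the data first appears. Let $e>d$ be odd. Up to terms $O(e+1)$:
\begin{enumerate}
\item[(a)] adding $\epsilon U^{e-1}$ to $a$ changes $v_a(x)$ by $-\epsilon x^e$;
\item[(b)] adding $(\epsilon_1,\epsilon_2)U^{e-1}$ to $(a_1,b)$ changes the ruled well by $-\epsilon_1x_1^e-e\,\epsilon_2x_1^{e-1}x_2$;
\item[(c)] adding $\epsilon\delta^{e-1}$ to $\theta$ changes the twisted well by $-\epsilon\eta^e$.
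\end{enumerate}
Statement (a) is immediate from (\ref{va}). Statement (c) holds because $\delta=\eta+O(2)$ and $\xi(0)\cdot x=\eta$.

For (b), write $V=\frac12|x-a(U)|^2$, where $U=n(U)\cdot(x-a(U))=x_1+O(2)$. The change of $a$ at fixed $U$ contributes $-x_1^{e-1}(\epsilon_1x_1+\epsilon_2x_2)$. The change of $n$ changes $U$ by
\[
-\frac{(e-1)\epsilon_2}{(d-1)\gamma_1}\,x_1^{e-d}x_2+O(e-d+2).
\]
This is multiplied by $-(x-a)\cdot a'=(d-1)\gamma_1x_1^{d-1}+O(d)$. The two contributions add up to (b).

In particular, each Taylor coefficient of these potentials depends on finitely many coefficients of the data. Truncating the data to polynomials and using Section 2 and Lemma \ref{zero}, we obtain
\begin{equation}\label{three}
\cA[W^0]=\cA[W^0+D]=\cA[W^0+E]=0 .
\end{equation}

The series $W^0+D+E$ begins with $W_d$. By (a)--(c), varying the coefficients of degree $e-1$ in the data leaves its terms of degree below $e$ unchanged, and adds an arbitrary element of $\cK_e$ in degree $e$. (In Case II, the change of $\kappa$ that occurs for $e=5$ affects $E$ only in degrees above $5$.) Fix a complement of $\cK_e$ in the forms of degree $e$. By induction on $e$, we can choose the data so that
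\begin{equation}\label{decomp}
W=W^0+D+E+\rho ,
\end{equation}
where $\rho$ has order greater than $d$ and $\rho_e$ lies in the complement of $\cK_e$ for every odd $e>d$.

\begin{lemma}\label{formal}
In (\ref{decomp}) we have $\rho=0$, and either $D=0$ or $E=0$.
\end{lemma}

\begin{proof}
Let $f$, $d_1$, $d_2$ be the orders of $\rho$, $D$, $E$, the zero series having infinite order. Put $N=d_1+d_2-2$. If $N$ is finite, then by (a)--(c) the numbers $d_1$, $d_2$ are odd and at least $d+2$, and the leading terms are
\begin{align*}
\text{Case I:}\quad& D_{d_1}=A_2x_2^{d_1}, & E_{d_2}&=Bx_1^{d_2-1}x_2,\\
\text{Case II:}\quad& D_{d_1}=A_1x_1^{d_1}+A_2x_2^{d_1}, & E_{d_2}&=B\eta^{d_2},
\end{align*}
with constants $A_i$, $B$. By the choice of $\kappa$, in Case II we have $A_2=0$ if $d_1=5$.

Lemma \ref{zero}, together with (\ref{e2}), (\ref{e3}) and (\ref{three}), gives
\begin{equation}\label{master}
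\langle\rho(u)\rangle+\cB(W_d,\rho_f)+\cB(D_{d_1},E_{d_2})=O\big(\min(f+d-2,N)+1\big).
\end{equation}
Terms involving an infinite order are omitted.

Suppose that $f$ is even and $f<N$. Then the part of degree $f$ gives $\langle\rho_f(u)\rangle=0$, which is impossible. Suppose that $f$ is odd and $f+d-2<N$. Applying $J^r$ to the part of degree $f+d-2$ gives $[W_d,\rho_f]_r=0$ for all even $r\geq2$. By Lemma \ref{kernel} we get $\rho_f\in\cK_f$, contrary to our choice. Thus $\rho=0$ if $N$ is infinite, and it remains to exclude a finite $N$.

If $N$ is finite, we have shown that $f+d-2\ge N$. The part of degree $N$ of (\ref{master}) is then
\[
\langle\rho_N(u)\rangle+\cB(W_d,\rho_{N-d+2})+\cB(D_{d_1},E_{d_2})=0 .
\]
Apply $J^{d+1}$ and put $Y=0$. The first term disappears. So does the second, by Lemma \ref{john}, since $\nabla W_d$ has degree $d-1$. Hence $[D_{d_1},E_{d_2}]_{d+1}=0$.

In Case I, however, this transvectant is a nonzero multiple of
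\[
A_2B\,x_2^{d_1-d-2}x_1^{d_2-d-2}.
\]
In Case II it is a nonzero multiple of
\begin{equation}\label{obst}
B\,\eta^{d_2-5}\big(A_1m_2^3x_1^{d_1-5}-A_2m_1^3x_2^{d_1-5}\big).
\end{equation}
For $d_1>5$ the two monomials in the bracket are different, and for $d_1=5$ we have $A_2=0$. So neither expression vanishes, a contradiction.
\end{proof}

Thus $W=W^0+D$ or $W=W^0+E$. As a formal series, $V$ is Cartesian, ruled or twisted.

\subsection{Convergence}

It remains to show that the data converge, given that $V$ does.

In the Cartesian case $v_{a_i}$ is the restriction of $V$ to an axis. The square root $U=x_i+\dots$ of $2v_{a_i}$ converges, and so does its inverse $U+a_i(U)$.

In the twisted case $V_0$, $\delta$ and $\xi$ are analytic. Let $\gamma(\sigma)=e^{\sigma\xi}0$, and write
\[
V(\gamma(\sigma))=\tfrac12|\xi(0)|^2F(\sigma)^2,\qquad V_0(\gamma(\sigma))=\tfrac12|\xi(0)|^2F_0(\sigma)^2 ,
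\]
with convergent series $F,F_0=\sigma+\dots$. Equation (\ref{twisted}) at $q=\gamma(\sigma)$ gives
\[
\theta\big(\delta(\gamma(\sigma))\big)=F^{-1}(F_0(\sigma))-\sigma .
\]
Since $\delta(\gamma(\sigma))=(m_1^2+m_2^2)\sigma+\dots$ is invertible, $\theta$ converges.

In the ruled case we use the following fact: a formal power series that is a root of a nonzero polynomial with convergent coefficients is itself convergent. Indeed, by Artin's approximation theorem \cite{Ar} it agrees to any prescribed order with a convergent root, and there are only finitely many roots.

Introduce formal coordinates $(U,\sigma)$ by
\[
x=a(U)+Un(U)+\sigma n^\perp(U),\qquad n^\perp=(-n_2,n_1).
\]
Then $2V=U^2+\sigma^2$, and $W=-x\cdot a+\frac12|a|^2$ is affine in $\sigma$. So the series $\ell=-n_2/n_1$, as a function of $x$, satisfies
\[
\pa_1^2W\,\ell^2+2\,\pa_1\pa_2W\,\ell+\pa_2^2W=0,\qquad \pa_1^2W\neq0 .
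\]
Hence $n(U(x))$ converges. So do, in turn, $\sigma=n^\perp\cdot\nabla V$, the root $U(x)$ of $U^2=2V-\sigma^2$, and $a(U(x))=x-Un-\sigma n^\perp$. Putting $x_2=0$ and inverting $U=x_1+\dots$, we find that $a$ and $n$ converge. This completes the proof of Theorem \ref{class}. \qed

\section{The special case $\kappa=1$}

For $\kappa=1$ we have $1+m_iq_i=e^{\phi_i}$. In polar coordinates centered at $(-1/m_1,-1/m_2)$, the potential (\ref{V0}) is, up to a constant,
\[
V_0=\frac{r^2}8+\frac{S_0(\varphi)}{r^2},\qquad
S_0=\frac1{8m_1^4\cos^2\varphi}+\frac1{8m_2^4\sin^2\varphi}.
\]
This is (\ref{TTW}) with $k=1$. Moreover,
\[
\xi=-m_1m_2\,\pa_\varphi,\qquad e^\delta=\frac{m_1}{m_2}\cot\varphi,\qquad
S_0=\frac{\cosh2\delta}{4m_1^2m_2^2}+\mathrm{const}.
\]
The level curves of $\delta$ are rays. The twist (\ref{twisted}) turns two rays with the same value of $S_0$ through the same angle, so it merely shears the angular well. We recover polar separable potentials of the kind found in \cite{OP}.

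For $\kappa\ne1$ the level curves of $\delta$ are arcs of conics, and $\xi$ no longer carries them into one another. Formula (\ref{obst}) shows why the parameter $\kappa$ appears. For $d_1=5$ its bracket vanishes precisely when $(A_1,A_2)$ is proportional to $(m_1^3,m_2^3)$. By (\ref{akappa}), this is the direction in which $V_0$ moves when $\kappa$ varies.

\section{Examples on the whole plane}

\subsection{Periodicity of all trajectories}

Fix $0<\mu<1$. Write $q_i=\sinh\psi_i$, and put
\begin{equation}\label{G0}
V_0(q)=\frac1{2(1-\mu^2)^2}\sum_{i=1}^2\Big(q_i-\mu\sqrt{1+q_i^2}\Big)^2,\qquad \Delta(q)=\psi_1-\psi_2 .
\end{equation}
In this section $R_\vartheta$ denotes the rotation about the origin through the angle $\vartheta$, and $\pa_\varphi=q_1\pa_{q_2}-q_2\pa_{q_1}$.

\begin{theorem}\label{global}
Let $\vartheta$ be an even real analytic function on $\R$ with $|\vartheta'(\sigma)|<\frac12e^{-|\sigma|}$. Then
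\begin{equation}\label{G}
V\big(R_{\vartheta(\Delta(q))}\,q\big)=V_0(q)
\end{equation}
defines a real analytic potential on $\R^2$. Every solution of (\ref{H}) other than the equilibrium is periodic with least period $2\pi$.
\end{theorem}

\begin{proof}
The map $q\mapsto R_{\vartheta(\Delta(q))}q$ has Jacobian $\mathcal D=1+\vartheta'(\Delta)\,\pa_\varphi\Delta$, and
\[
|\pa_\varphi\Delta|=\Big|\frac{\sinh\psi_1}{\cosh\psi_2}+\frac{\sinh\psi_2}{\cosh\psi_1}\Big|\le2e^{|\Delta|}.
\]
So $\mathcal D>0$, and the map takes each circle about the origin bijectively to itself. It is therefore an analytic diffeomorphism of $\R^2$. Like $V_0$, the potential $V$ is analytic, tends to $+\infty$ at infinity, and has exactly one critical point. In particular the flow of $H$ is complete.

In Section 2.4 take $\kappa=\mu^{-2}$ and $m_1=m_2=\mu\sqrt{1-\mu^2}$, and move the origin to the zero of $\xi$. The new coordinates are $\sinh\psi_i$, with $\psi_i=\phi_i/\mu+\operatorname{artanh}\mu$. Then (\ref{V0}) becomes (\ref{G0}), $\delta=\mu\Delta$, and $\xi$ is a constant multiple of $\pa_\varphi$. Up to the rotation $R_{\vartheta(0)}$, the potential (\ref{G}) is thus a twisted well. The time $2\pi$ map is analytic on $\R^4$ and is the identity near the equilibrium. Hence it is the identity everywhere.

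Finally, choose a Riemannian metric on $\R^4$ that is invariant under this action of the circle. The downward gradient flow of $H$ commutes with the action, so it preserves least periods. It carries every point into any given neighborhood of the equilibrium, where the least period is $2\pi$.
\end{proof}

\subsection{Absence of polynomial integrals}

\begin{theorem}\label{nonint}
Suppose that the function $\vartheta$ of Theorem \ref{global} satisfies no algebraic differential equation. Then, on any connected open subset of the plane, every integral of $H$ that is polynomial in the momenta with smooth coefficients is a polynomial in $H$. Likewise, every differential operator with smooth coefficients that commutes with $\hat H=-\frac{\hbar^2}2\nabla^2+V$ is a polynomial in $\hat H$.
\end{theorem}

An explicit admissible function is
\[
\vartheta(\sigma)=\epsilon\,\operatorname{Re}\Gamma(1+i\sigma),\qquad \epsilon\ne0\text{ small}.
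\]
The bound on $\vartheta'$ follows from Stirling's formula, since $\pi/2>1$. Also, $\Gamma(1+i\sigma)$ is a root of $y^2-2\epsilon^{-1}\vartheta\,y+\pi\sigma/\sinh\pi\sigma$. If $\vartheta$ satisfied an algebraic differential equation, then so would $\Gamma$, contrary to H\"older's theorem \cite{Ho}.

\begin{proof}
Let $I=I_N+I_{N-1}+\dots$ be an integral of degree $N\ge1$, expanded in forms in $p$. Then
\begin{equation}\label{det}
p\cdot\pa_xI_N=0,\qquad p\cdot\pa_xI_{N-2}=\nabla V\cdot\pa_pI_N .
\end{equation}
The Weyl symbol of an operator commuting with $\hat H$ satisfies the same two equations, so we treat both cases together.

By the first equation, $I_N$ is a polynomial in $p_1$, $p_2$ and $x_1p_2-x_2p_1$. In the second, replace each term $F(x)p_1^jp_2^l$ by $\pa_2^j(-\pa_1)^lF$. The left side becomes zero. We are left with the linear compatibility condition of \cite{PW}, an equation $\mathcal LV=0$ of order $N$ with polynomial coefficients. By analyticity it holds on the whole plane. The principal symbol $\Sigma(x,\chi)$ of $\mathcal L$ is the derivative of $I_N(x,p)$ along rotations of $p$, evaluated at $p=(\chi_2,-\chi_1)$.

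It suffices to prove that $\Sigma=0$. For then $I_N=F(x)|p|^N$ with $N$ even, and $F$ is constant by (\ref{det}). Subtracting a multiple of $H^{N/2}$, or of $\hat H^{N/2}$, lowers the degree, and integrals of degree zero are constant.

In the variables $q$ we have
\[
\nabla_x=R_\vartheta\Big(\nabla_q-\frac{\vartheta'}{\mathcal D}\,(\nabla_q\Delta)\,\pa_\varphi\Big),\qquad
\nabla_x\Delta=\frac{R_\vartheta\nabla_q\Delta}{\mathcal D}.
\]
So $\mathcal LV$ is a rational function of the quantities
\begin{equation}\label{list}
e^{\psi_2},\quad e^{\Delta},\quad e^{i\vartheta(\Delta)},\quad\vartheta'(\Delta),\ \dots,\ \vartheta^{(N)}(\Delta).
\end{equation}
Its partial derivative with respect to the last of them is
\begin{equation}\label{top}
-\mathcal D^{-N-1}\,(\pa_\varphi V_0)\ \Sigma\big(R_\vartheta q,\ R_\vartheta\nabla_q\Delta\big).
\end{equation}
This is clear for $N=1$, and each further differentiation contributes a factor $\nabla_x\Delta$.

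The function $e^{i\vartheta}$ satisfies no algebraic differential equation, because $\vartheta$ satisfies none. This remains true with coefficients in $\mathbb C(e^\sigma)$, since $e^\sigma$ does satisfy one. The quantities (\ref{list}) are therefore algebraically independent functions of $(\psi_2,\Delta)$. So the rational function vanishes identically, and so does (\ref{top}).

Since $\pa_\varphi V_0\not\equiv0$, it follows that $\Sigma(Rq,R\nabla\Delta(q))=0$ for every $q$ and every rotation $R$. On each circle about the origin, $q\cdot\nabla\Delta=\tanh\psi_1-\tanh\psi_2$ changes sign. Thus the angle between $q$ and $\nabla\Delta$ fills an interval. For each $x\neq0$, the form $\Sigma(x,\cdot)$ then vanishes on an open cone, and hence $\Sigma=0$.
\end{proof}

\section{Conclusion}

The analytic isochronous wells in the plane are exactly the Cartesian, ruled and twisted ones. The potential (\ref{TTW}) with $k=1$ is one point of the twisted family, and it is deformed by a parameter $\kappa$ and an arbitrary even function $\theta$.

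The systems of Section 5 do have three functionally independent real analytic integrals. These are obtained by composing the quadratic integrals of the oscillator with the map (\ref{Boch}). Yet no integral independent of $H$ is polynomial in the momenta. Closure of all trajectories, even with a constant period and an everywhere analytic potential, therefore implies neither separation of variables nor polynomial integrability.

Three problems remain. The first is the classification for unequal frequencies, which would cover (\ref{TTW}) for all rational $k$. The second is the case of a period that depends on the energy, as in the Kepler problem. The third is the classification in higher dimensions, where the ruled wells of Section 2.3 already provide examples.

\end{document}
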